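\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\PT}{\mathsf{PT}}
\DeclareMathOperator{\Spec}{Spec}
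\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\length}{length}

\begin{document}
\baselineskip=14.5pt
\title{Uniform bounds for stable pair invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Calabi--Yau threefold of Picard rank one with ample generator $H$.
We prove that the moduli spaces of stable pairs of fixed degree and Euler characteristic
on all such threefolds form a bounded family. No bound on $H^3$ is assumed.
Hence in each degree the stable pair, Gromov--Witten and Gopakumar--Vafa invariants take only finitely many values,
as predicted by Yau's finiteness conjecture.
We also show that the number of curves on $X$ of degree at most a fixed small multiple of $(H^3)^{1/3}$
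is bounded by an absolute constant.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Stable pairs on strict Calabi--Yau threefolds}
In this paper a Calabi--Yau threefold is a smooth complex projective threefold $X$
with $\omega_X \cong \CO_X$ and $H^1(X,\CO_X)=0$.
Let $P_n(X,\beta)$ be the moduli space of stable pairs $(F,s)$ with $\chi(F)=n$ and $[F]=\beta$ \cite{PT}.
By Behrend's theorem \cite{B} the Pandharipande--Thomas invariant
\begin{equation} \label{behrend}
\mathsf{P}_{n,\beta} = \int_{[P_n(X,\beta)]^{\text{vir}}} 1 = e\big( P_n(X,\beta), \nu \big)
\end{equation}
is the Euler characteristic weighted by the Behrend function $\nu$.
So it is constant under deformations of $X$, and it depends only on the scheme $P_n(X,\beta)$.

Oberdieck \cite{O} proved the analog of \eqref{behrend} for the reduced invariants of the product of a K3 surface and an elliptic curve.
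In classes which are primitive on the K3 surface these invariants are now known to be the coefficients of the reciprocal of the Igusa cusp form \cite{OPix, OS}.
The calculation starts by deforming to one convenient K3 surface.
No such reduction is available for Calabi--Yau threefolds in our sense, which have not been classified.
Yau's conjecture that they form finitely many deformation families is open.
This leaves a basic question: \emph{can the number of curves of a given degree on a Calabi--Yau threefold be arbitrarily large?}

In degree $0$ the Donaldson--Thomas invariants are determined by the Euler characteristic $e(X)$,
which is bounded by a recent theorem of Xu \cite{Xu}.
Here we answer the question in all positive degrees when $X$ has Picard rank one.
Let $H$ be an ample generator of $\Pic(X)$ modulo torsion, and set
\[
P_n(X,d) = \bigsqcup_{H\cdot\beta=d} P_n(X,\beta), \qquad
\PT^X_d(q) = \sum_{n \in \BZ} \ \sum_{H\cdot\beta=d} \mathsf{P}_{n,\beta}\, q^n .
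\]

\begin{thm} \label{Thm_series}
Let $d \geq 1$. As $X$ runs over all Calabi--Yau threefolds of Picard rank one,
the series $\PT^X_d(q)$ takes only finitely many values.
\end{thm}

For example, the virtual number of lines, which is $2875$ for the quintic, is bounded by an absolute constant.
Threefolds with bounded $H^3$ form a bounded family \cite{KM},
so the content of the theorem is that no bound on $H^3$ is needed.

\subsection{Moduli spaces and curves of small degree}
Theorem~\ref{Thm_series} comes from two geometric statements.
A set of projective schemes is \emph{bounded} if each member is isomorphic to a fiber
of one fixed projective morphism of schemes of finite type.

\begin{thm} \label{Thm_moduli}
Let $n \in \BZ$ and $d \geq 1$. The schemes $P_n(X,d)$,
for all Calabi--Yau threefolds $X$ of Picard rank one, form a bounded set.
\end{thm}

\begin{thm} \label{Thm_curves}
There are absolute constants $c>0$ and $N$ with the following property.
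A Calabi--Yau threefold of Picard rank one contains at most $N$ integral curves $C$ with
\[ H \cdot C \ \leq\ c\, (H^3)^{1/3}. \]
Each of them has arithmetic genus at most $1$.
\end{thm}

Theorem~\ref{Thm_curves} is a threefold counterpart of the results of Miyaoka \cite{Mi} and Rams--Sch\"utt \cite{RS}
that a K3 surface of large degree contains at most $24$ rational curves of small degree.

We outline the proof. Suppose $H^3$ is large and rescale $H$ to a $\BQ$-divisor $D$ of volume about $1$.
Every surface in $X$ then has large $D$-degree.
This forces $kD$ to separate jets of order proportional to $k$ away from finitely many curves (Section~\ref{Sec_positivity}).
A curve of small $D$-degree has to be one of these exceptions, and it is rational or elliptic.
Each rational one contributes a definite amount to the first cohomology of a twist of $\Sym^k\Omega_X$, which we bound by Riemann--Roch.
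Each elliptic one contributes a definite amount to the intersection of two Wronskian divisors, which we bound by B\'ezout's theorem.
This gives Theorem~\ref{Thm_curves}.

For Theorem~\ref{Thm_moduli} we must also bound the nilpotent structure of the moduli space,
including at reducible and non-reduced curves.
We therefore prove both estimates for families over $\BC[t]/t^w$ (Section~\ref{Sec_small}).
A family which moves contributes an amount proportional to $w$.
In Section~\ref{Sec_bounded} we show that a failure of Theorem~\ref{Thm_moduli} would produce such families for all $w$.

\vspace{4pt}
\noindent \textbf{Remark.}
The idea of bounding normalized Seshadri constants away from codimension two,
and of deducing uniform bounds from jets, is due to Xu \cite{Xu}.
Proposition~\ref{Prop_jets} is a statement of this kind for Picard rank one.
We give a direct proof using the methods of \cite{EL, ELK}, and no result of \cite{Xu} is assumed.
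The curves which concern us lie inside the excluded set of codimension two.
The new part of the paper is the control of this set and of the deformations of curves in it.

\vspace{4pt}
\noindent \textbf{Remark.}
We do not bound $H^3$, so Yau's conjecture remains open in Picard rank one.
We also do not treat higher Picard rank, where curves of small degree can sweep out surfaces.
The proofs of Theorems~\ref{Thm_series} and~\ref{Thm_moduli} give no explicit bounds.

\subsection{Applications}
Let $\mathsf{GW}^X_{g,d}$ and $\mathsf{n}^X_{g,d}$ be the genus $g$ Gromov--Witten and Gopakumar--Vafa invariants of $X$,
summed over the classes of degree $d$.

\begin{cor} \label{Cor_GW}
Let $d \geq 1$. As $X$ runs over all Calabi--Yau threefolds of Picard rank one,
the sequences $(\mathsf{GW}^X_{g,d})_{g \geq 0}$ and $(\mathsf{n}^X_{g,d})_{g \geq 0}$ take only finitely many values.
\end{cor}

We also obtain a criterion for boundedness in terms of curves.

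\begin{cor} \label{Cor_Yau}
Let $d \geq 1$. There are only finitely many deformation families of Calabi--Yau threefolds of Picard rank one which contain
\begin{enumerate}
\item[(i)] an integral curve of degree at most $d$ and arithmetic genus at least $2$, or
\item[(ii)] more than $N$ integral curves of degree at most $d$.
\end{enumerate}
\end{cor}

\section{Preliminaries}
Throughout, $X$ is a Calabi--Yau threefold of Picard rank one and $\Omega = \Omega_X$. Set
\[ \ell = \lfloor (H^3)^{1/3} \rfloor, \qquad D = H/\ell. \]
Then $1 \leq D^3 \leq 8$, and
\begin{equation} \label{large}
\text{every surface in } X \text{ is numerically equivalent to } aD \text{ with } a \geq \ell.
\end{equation}
The symbols $c_1, c_2, \ldots$ denote positive absolute constants.
The integer $k$ is always taken large and divisible, depending on $X$ and on all other data under discussion.
We will often use that a map between sheaves of dimension $\leq 1$ with cokernel of finite length is surjective on $H^1$.

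\subsection{A genus inequality}
We begin with a consequence of Serre vanishing, valid in every characteristic.

\begin{lemma} \label{Lemma_Serre}
Let $\pi : V \to V'$ be a morphism of projective varieties, let $L, A$ be line bundles on $V$ with $A$ ample, and let $M = L \otimes A$.
Let $\Fb \subset \CO_V$ be a non-zero ideal such that $\Fb \otimes L$ is globally generated
and the image in $V'$ of the zero locus of $\Fb$ has dimension $\leq 1$.
Then
\[ Q_n = \pi_{\ast} M^n \,/\, \pi_{\ast}( \Fb^n \otimes M^n) \]
has dimension $\leq 1$, and for $n \gg 0$ we have $H^i(\pi_{\ast}M^n) = H^i(Q_n)$ for all $i \geq 1$.
\end{lemma}
\begin{proof}
The sheaf $Q_n$ is supported on the image of the zero locus.
Let $\sigma : \widetilde{V} \to V$ be the blow-up of $\Fb$, with exceptional divisor $E$.
Generators of $\Fb \otimes L$ embed $\widetilde{V}$ in $V \times \p^s$ so that $\CO(1)$ restricts to $\sigma^{\ast}L(-E)$.
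Hence $\sigma^{\ast}M(-E)$ is ample.
For $n \gg 0$ its $n$-th power has no higher cohomology and no higher direct images on $V'$,
and its direct image is $\pi_{\ast}(\Fb^n \otimes M^n)$.
So the latter sheaf has no higher cohomology.
\end{proof}

\begin{lemma} \label{Lemma_genus}
Let $L$ be a line bundle on $X$, and let $\Fb \subset \CO_X$ be an ideal with zero locus of dimension $\leq 1$
such that $\Fb \otimes L$ is globally generated.
Let $Y \subset X$ be a closed subscheme of dimension $\leq 1$, and let $a \geq 1$.
If $\Fb \subset I_Y^a$ at the generic point of every curve in $Y$, then
\[ \chi(\CO_Y) \ \geq\ -\frac{2}{a}\, L \cdot Y. \]
\end{lemma}
\begin{proof}
After spreading out and specializing, we may assume the ground field is algebraically closed of characteristic $p>0$.
Let $q$ be a power of $p$.
The pullback of $\CO_Y$ by the $q$-th power Frobenius is $G_q = \CO_X/I_Y^{[q]}$.
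Frobenius is flat and multiplies $\mathrm{ch}_i$ by $q^i$.
Since $c_1(X)=0$, Riemann--Roch gives
\begin{equation} \label{RRFrob}
\chi(G_q \otimes M^n) = q^3 \chi(\CO_Y) + q^2 n\, M \cdot Y, \qquad M = L \otimes H.
\end{equation}
The local ring of $X$ at the generic point of a curve in $Y$ has dimension $2$ and infinite residue field.
Hence $I_Y$ has a reduction $(g_1,g_2)$ there, and
$I_Y^{2q+s} \subset (g_1,g_2)^{2q} \subset I_Y^{[q]}$
for some $s$ independent of $q$.
Take $n = \lceil (2q+s)/a \rceil$.
Then $G_q$ modulo its $0$-dimensional torsion is a quotient of $\CO_X/\Fb^n$.
For $q \gg 0$, Lemma~\ref{Lemma_Serre} with $\pi = \mathrm{id}$ and the vanishing of $H^1(X,M^n)$ give $H^1(G_q \otimes M^n)=0$.
So \eqref{RRFrob} is non-negative. Letting $q \to \infty$ we find
$\chi(\CO_Y) \geq -\frac{2}{a}(L+H)\cdot Y$.
Now replace $(\Fb,L,a)$ by $(\Fb^j,L^j,ja)$ and let $j \to \infty$.
\end{proof}

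\subsection{Wronskians}
Let $L = \CO_X(kD)$, and let $J^m(L)$ be the bundle of $m$-jets of $L$, of rank
\[ r = \binom{m+3}{3}. \]
Since $\omega_X$ is trivial, $\det J^m(L) = L^r$.
A \emph{Wronskian of type $(k,m)$} is an element of the image of
\[ \textstyle\bigwedge^r H^0(X,L) \to H^0(X,L^r). \]
For $x \in X$ let $\cork_j(x)$ be the dimension of the cokernel of $H^0(X,L) \to L \otimes \CO_X/\Fm_x^{j+1}$.
It is non-decreasing in $j$. Every Wronskian $W$ of type $(k,m)$ satisfies
\begin{equation} \label{weight}
\mult_x W \ \geq\ \sum_{j=0}^m \cork_j(x).
\end{equation}
To see this we may assume $W$ comes from $s_1 \wedge \dots \wedge s_r$,
where the basis $s_i$ is adapted to the filtration by order of vanishing at $x$.
If $o_i$ is the order of $s_i$, then $\det(\partial^{\alpha}s_i)_{|\alpha| \leq m}$ has order at least
\[
\sum_i o_i - \sum_{|\alpha| \leq m} |\alpha|
= \sum_{j \geq 0} \Big( \# \{ \alpha : |\alpha| \leq \min(j,m) \} - \# \{ i : o_i \leq j \} \Big).
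\]
All terms are non-negative, and the $j$-th is at least $\cork_j(x)$ for $j \leq m$.

We will also use weighted jets. Let $f : T \to X$ be a morphism, let
$0 = V_0 \subset V_1 \subset \dots \subset V_s = f^{\ast}\Omega$
be subbundles, and choose weights $2 > w_1 > \dots > w_s \geq 1$.
The completion of $T \times X$ along the graph of $f$ has local coordinates $u_1,u_2,u_3$ over $T$ which are adapted to the flag.
Give a coordinate belonging to $V_i/V_{i-1}$ the weight $w_i$.
Quadratic terms have larger weight than all linear ones,
so the ideal spanned by the monomials of weight $>m$ is independent of the coordinates.
It defines a quotient bundle $J^m_w(L)$ of $f^{\ast}J^m(L)$ with graded pieces
\[ f^{\ast}L \otimes \bigotimes_i \Sym^{a_i}(V_i/V_{i-1}), \qquad \sum_i a_i w_i \leq m. \]
Among the monomials of weight $\leq m$, the mean exponent of a variable of weight $w_i$ is
\begin{equation} \label{mean} \frac{m}{4w_i} + O(1), \end{equation}
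with an absolute implied constant.

\begin{lemma} \label{Lemma_Wronskian}
Let $C \subset X$ be an integral curve.
If $m$ exceeds an absolute constant and $k D \cdot C \leq m/1000$,
then every Wronskian of type $(k,m)$ has multiplicity at least $c_1 r m$ along $C$.
\end{lemma}
\begin{proof}
Let $j = \lfloor m/2 \rfloor$. By \eqref{weight} it suffices to show that
$\cork_j(x)$ is at least an absolute positive multiple of $j^3$ for general $x \in C$.
Let $f : \widetilde{C} \to X$ be the normalization of $C$. The bundle $f^{\ast}\Omega$ has degree $0$.

Suppose first that $f^{\ast}\Omega$ is semistable, and let $\CN$ be the kernel of $f^{\ast}\Omega \to \Omega_{\widetilde{C}}$.
The $i$-jet of a section of $L$ of multiplicity exactly $i$ along $C$
is a non-zero section of the subbundle $\Sym^i\CN \otimes f^{\ast}L$ of $\Sym^i f^{\ast}\Omega \otimes f^{\ast}L$.
This subbundle has rank $i+1$ and $\mu_{\max} \leq kD\cdot C$, hence
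\begin{equation} \label{h0curve} h^0(\Sym^i\CN \otimes f^{\ast}L) \leq (i+1)(kD\cdot C+1). \end{equation}
So the $j$-jets at $x$ of sections of $L$ span a space of dimension at most $\binom{j+2}{2}(m/1000+1)$.
This is less than half of $\binom{j+3}{3}$.

Otherwise let $\mu_1 \geq \mu_2 \geq \mu_3$ be the Harder--Narasimhan slopes of $f^{\ast}\Omega$, listed with multiplicity,
and let $\mu = \max |\mu_i| \geq 1/2$.
Give the Harder--Narasimhan filtration the weights $w_i = \frac{3}{2} + \frac{\mu_i}{4\mu}$ and let $Q = J^j_w(L)$.
Since $\sum \mu_i = 0$, we have
\[ \sum_i \frac{\mu_i}{w_i} = - \sum_i \frac{\mu_i^2}{6 \mu w_i} \leq - \frac{2\mu}{21}. \]
By \eqref{mean} the slope of $Q$ is at most $-\mu j/42 + O(\mu) + kD\cdot C \leq -\mu m/200$.
The graded pieces of $Q$ are semistable of slope at least $-\mu m$.
Let $Q'$ be the quotient of $Q$ by the saturation of the image of $H^0(X,L) \otimes \CO_{\widetilde{C}}$.
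This saturation has non-negative degree, so
\[ -\mu m \rk Q' \ \leq\ \deg Q' \ \leq\ \deg Q \ \leq\ - \frac{\mu m}{200} \rk Q. \]
Hence $\cork_j(x) \geq \rk Q' \geq \rk Q/200$ for general $x \in C$.
\end{proof}

\section{Positivity away from curves} \label{Sec_positivity}
\subsection{Overview}
Let $\epsilon = 10^{-7}$. We prove the following two results.

\begin{prop} \label{Prop_jets}
There is an absolute constant $\ell_0$ such that for $\ell \geq \ell_0$ the following holds.
There is a closed subset $B \subset X$ of dimension $\leq 1$ such that, for all sufficiently divisible $k$,
the sections of $kD$ separate $\epsilon k$-jets at every point of $X \setminus B$.
\end{prop}

Let $\pi : \p \to X$ be the bundle of rank one quotients of $\Omega$, and let $\xi = c_1(\CO_{\p}(1))$.
Set $\tau = 14/\epsilon$ and
\[ \CL_k = \CO_{\p}\big(k(\xi + \tau D)\big), \qquad \CE_k = \pi_{\ast}\CL_k = \Sym^k\Omega \otimes \CO_X(\tau k D). \]

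\begin{prop} \label{Prop_H1}
Let $\ell \geq \ell_0$, and let $k$ be large and divisible.
If $\Fa \subset \CO_{\p}$ is an ideal containing the base ideal of $\CL_k$, then
$G = \CE_k/\pi_{\ast}(\Fa \otimes \CL_k)$ has dimension $\leq 1$ and
\[ h^1(G) \leq c_2 k^5. \]
\end{prop}

\subsection{Covering families}
Let $\epsilon_1 = 10^{-3}$.

\begin{lemma} \label{Lemma_covering}
Let $\ell > 4$. There is no family $(C_u,x_u)_{u \in U}$ of pointed integral curves over a variety $U$
such that the $C_u$ sweep out a dense subset of $X$ and
\[ D \cdot C_u < \epsilon_1 \mult_{x_u} C_u. \]
\end{lemma}
\begin{proof}
Suppose such a family exists. We may shrink $U$ and pass to finite covers.
So assume that $U$ is smooth and affine and that $\mu = \mult_{x_u}C_u$ is constant.

We recall the differentiation argument of \cite{ELK}.
Let $\Sigma \subset X \times U$ be a subvariety which dominates $X$.
Suppose that for all $u$, every section of $kD$ of multiplicity $\geq a$ at $x_u$ vanishes on $\Sigma_u$.
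Let $s = (s_u)$ be a family of sections of multiplicity $\geq a+b$ at $x_u$.
The derivatives of $s$ of order $\leq b$ along $U$ have multiplicity $\geq a$ at $x_u$, so they vanish on $\Sigma$.
At a general point of $\Sigma$ the tangent space of $U$ surjects onto the normal space of $\Sigma$.
Hence $s$ has multiplicity $>b$ along $\Sigma$.

Fix $k$ large and divisible. Let $V_u$ be the linear system of divisors in $|kD|$ of multiplicity $\geq k/2$ at $x_u$,
where $u$ is general.
A divisor in $|kD|$ of multiplicity $\geq \epsilon_1 k$ at $x_u$ contains $C_u$.
By differentiation, all members of $V_u$ have multiplicity $\geq k/4$ along $C_u$.

We claim that no fixed component $S_u$ of $V_u$ contains $C_u$.
Otherwise the $S_u$ also sweep out $X$.
Since $D^3 \geq 1$, there is a family of divisors in $|kD|$ of multiplicity $\geq 3k/4$ at $x_u$.
By differentiation they contain $\frac{k}{4}S_u$, which contradicts \eqref{large}.
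So the base ideal $\Fb_u$ of the moving part of $V_u$ lies in $I_{C_u}^{k/4}$ at the generic point of $C_u$.
Lemma~\ref{Lemma_genus} gives
\[ \chi(\CO_{C_u}) \geq -8 D\cdot C_u > -8\epsilon_1\mu. \]
On the other hand $\chi(\CO_{C_u}) = 1-g-\delta$, where $\delta \geq \mu-1$ is the total delta invariant of $C_u$ and $g$ is its geometric genus.
Since $X$ is not uniruled, $g \geq 1$.
It follows that $\mu=1$, and then that $C_u$ is smooth of genus $1$.

For two distinct general members, Lemma~\ref{Lemma_genus} applied to $\Fb_u\Fb_{u'}$ gives
\[ -\length(C_u \cap C_{u'}) = \chi(\CO_{C_u \cup C_{u'}}) > -32\epsilon_1. \]
So they are disjoint. Replace $U$ by a smooth open subset of its image in the Hilbert scheme.
The total space of the family then maps injectively and dominantly to $X$.
By Zariski's main theorem it is an open subset of $X$, proper over the surface $U$.
The closure of the preimage of a curve in $U$ is a surface in $X$ disjoint from the general $C_u$.
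This is impossible since every surface in $X$ is ample.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_jets}}
The Seshadri constant $\varepsilon(D;x)$ is the infimum of $D\cdot C/\mult_xC$ over the integral curves through $x$.
It equals the limit of $s_k(x)/k$, where $s_k(x)$ is the largest order of jets which $kD$ separates at $x$ \cite[Theorem 5.1.17]{L}.
The Hilbert scheme has countably many components.
So if $\varepsilon(D;x)<a$ at every point of a subvariety $T$,
then there is a family of pointed integral curves $(C_u,x_u)$ with $D \cdot C_u < a\mult_{x_u}C_u$ such that the $x_u$ are dense in $T$.
Taking $T=X$, Lemma~\ref{Lemma_covering} shows that $\varepsilon(D;x) \geq \epsilon_1$ for some $x$.
Hence there is a non-zero Wronskian $W$ of some type $(k,m)$ with $m = \epsilon_1k/2$ large.

We claim that for large $\ell$ no surface $T$ consists of points with $\varepsilon(D;x) \leq \epsilon$.
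Otherwise take a family as above with $a = 2\epsilon$ and constant multiplicity $\mu$.
By Lemma~\ref{Lemma_covering} the curves do not sweep out $X$, so they lie in $T$ and sweep it out.
By the Ein--Lazarsfeld inequality \cite{EL}, \cite[Proposition 5.2.3]{L},
their strict transforms on a resolution of $T$ have self-intersection at least $\mu(\mu-1)$.
The Hodge index theorem gives
\[ (2\epsilon\mu)^2 > (D\cdot C_u)^2 \geq (D^2\cdot T)\,\mu(\mu-1) \geq \mu(\mu-1). \]
Hence $\mu=1$ and $D\cdot C_u<2\epsilon$.
By Lemma~\ref{Lemma_Wronskian} the section $W$ of $rkD$ has multiplicity at least $c_1rm$ along the $C_u$, and so along $T$.
By \eqref{large} we get $c_1\epsilon_1\ell \leq 2$. This proves the claim.

Let $X_k$ be the open set on which $kD$ separates $\epsilon k$-jets.
Multiplying sections shows $X_k \subset X_{jk}$.
So $X_k$ is independent of $k$ once $k$ is sufficiently divisible, and it then contains all points with $\varepsilon(D;x)>\epsilon$.
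Let $B$ be its complement. \qed

\subsection{Proof of Proposition~\ref{Prop_H1}}
Give the kernel of $\pi^{\ast}\Omega \to \CO_{\p}(1)$ the weight $3/2$ and the quotient the weight $1$.
For $m=\epsilon k$ the bundle $J^m_w(\CO_X(kD))$ on $\p$ is globally generated outside $\pi^{-1}(B)$, and so is its determinant.
By \eqref{mean} the determinant is a positive multiple of
\[ \Big( \frac{m}{4} - \frac{m}{6} + O(1) \Big) \xi + kD. \]
Hence for every rational $a \geq 13/\epsilon$ the stable base locus of $\xi+aD$ lies in $\pi^{-1}(B)$.
In particular $\xi+\tau D$ is nef over every subvariety of $X$ which meets $B$ in a finite set.

Since $\tau>13/\epsilon$, we can write some $\CL_{k_0}$ as $L \otimes A$,
where $A$ is very ample and the base ideal $\Fb$ of $L$ has its zeros over $B$.
For $k=nk_0$ the base ideal of $\CL_k$ contains $\Fb^n$.
So $G$ is a quotient of the sheaf $Q_n$ of Lemma~\ref{Lemma_Serre}.
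That lemma also shows $H^2(\CE_k)=H^3(\CE_k)=0$. Therefore
\begin{equation} \label{h1chi} h^1(G) \leq h^1(\CE_k) = h^0(\CE_k) - \chi(\CE_k). \end{equation}

We have $\chi(\CE_k) = (\xi+\tau D)^5k^5/120 + O(k^4)$ and
\[
(\xi+\tau D)^5 = 10\tau^3D^3 - 5\tau\, c_2(X)\cdot D - e(X), \qquad
(\xi+\tau D)^4\cdot D = 6\tau^2D^3 - c_2(X)\cdot D.
\]
The second number is non-negative, because $\xi+\tau D$ is nef over a general very ample surface.
Moreover $e(X) = 2-2h^{2,1}(X) \leq 2$.
So $-\chi(\CE_k)$ is at most an absolute multiple of $k^5$.

To bound $h^0(\CE_k)$, blow up a point $x \notin B$ and let $E$ be the exceptional divisor.
The class $D-\frac{\epsilon}{2}E$ is ample.
A smooth complete intersection curve $\Gamma$ for a multiple of this class satisfies $E\cdot\Gamma \geq \frac{\epsilon^2}{32}D\cdot\Gamma$.
Let $s \neq 0$ be a section of $\CE_k$ vanishing to order $a$ at $x$.
For general $\Gamma$ it defines an effective divisor of class $k\xi+\tau kD-aE$ on $\p\times_X\Gamma$.
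Intersecting with the square of the nef class $\xi+\tau D$ gives
\[ 3\tau k\, D\cdot\Gamma - a\, E\cdot\Gamma \geq 0. \]
Hence $a \leq 96\tau k/\epsilon^2$, and sections of $\CE_k$ are determined by their jets of this order at $x$.
As $\CE_k$ has rank $\binom{k+2}{2}$, the dimension $h^0(\CE_k)$ is at most an absolute multiple of $k^5$.
The claim follows from \eqref{h1chi}. \qed

\section{Curves of small degree} \label{Sec_small}
\subsection{Genus and conormal bundle}
In this section $\ell \geq \ell_0$, and all Wronskians are of type $(k,m)$ with $m=\epsilon k$.
They are sections of $rkD$ without common zeros outside $B$.
We call an integral curve $C \subset X$ \emph{small} if $D\cdot C \leq \delta_0$.
Here $\delta_0 \leq \epsilon/1000$ is an absolute constant which we fix after the next lemma.

\begin{lemma} \label{Lemma_chi}
There are only finitely many small curves.
If $Z$ is a reduced union of small curves and $Y \subset X$ is a closed subscheme with $I_Z^j \subset I_Y$, then
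\[ \chi(\CO_Y) \geq -c_3\, j\, D\cdot Y. \]
\end{lemma}
\begin{proof}
By Lemma~\ref{Lemma_Wronskian} all Wronskians have multiplicity at least $c_1\epsilon rk$ along a small curve.
In particular small curves lie in $B$.
Apply Lemma~\ref{Lemma_genus} to the ideal generated by the Wronskians, with $L=\CO_X(rkD)$ and $a=\lfloor c_1\epsilon rk/j\rfloor$.
\end{proof}

The constant $c_3$ does not depend on $\delta_0$. We choose $\delta_0$ such that $6c_3\delta_0<1$.

\begin{lemma} \label{Lemma_types}
Let $C$ be a small curve with normalization $f:\widetilde{C}\to X$. Then $C$ has arithmetic genus at most $1$, and one of the following holds.
\begin{enumerate}
\item[(i)] $C$ is smooth of genus $1$, and $f^{\ast}\Omega$ is semistable.
\item[(ii)] $\widetilde{C}\cong\p^1$, and $f$ lifts to $g:\widetilde{C}\to\p$ with $\deg g^{\ast}\xi\leq-2$ and $\mu_{\max}(g^{\ast}\Omega_{\p})\leq9$.
\end{enumerate}
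\end{lemma}
\begin{proof}
By the choice of $\delta_0$, we have $\chi(\CO_Y)\geq0$ whenever $I_C^2\subset I_Y$.
Taking $Y=C$ shows that $C$ is smooth of genus $1$, or is rational with at most one node or cusp.
Let $\CN$ and $\CT$ be the kernel and image of $f^{\ast}\Omega\to\Omega_{\widetilde{C}}$.
If $\CN\to M$ is a quotient line bundle, the map $I_C\to f_{\ast}M$ has cokernel of finite length.
Its kernel defines a subscheme $Y$ with
\[ 0\leq\chi(\CO_Y)\leq\chi(\CO_C)+\chi(M). \]
In genus $1$ we get $\deg M\geq0$. So $\CN$, and with it $f^{\ast}\Omega$, is semistable of degree $0$.

In genus $0$ we get $\deg M\geq-2$, and $\deg\CT$ is $-2$ or $-3$.
So the summands of $f^{\ast}\Omega$ have degrees between $-3$ and $6$.
Let $g$ be the lift defined by the quotient $\CT$.
Then $g^{\ast}\Omega_{\p}$ is an extension of $\CN\otimes\CT^{-1}$ by $f^{\ast}\Omega$.
\end{proof}

\subsection{Families of finite order} \label{Sec_families}
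Let $R=\BC[[t]]$. A \emph{family of order $w\geq1$} consists of the following data:
\begin{itemize}
\item a flat projective curve $\CC\to\Spec R$ with regular total space,
whose special fiber $\CC_0$ is a connected reduced nodal curve with smooth components,
\item a morphism $f:\CC^{(w)}\to X$, where $\CC^{(w)}=\CC\otimes R/t^w$,
\item the generic point $\zeta$ of a component of $\CC_0$ which is not contracted by $f$.
\end{itemize}
Let $\eta=f(\zeta)$, let $C_{\eta}\subset X$ be the closure of $\eta$, and set
\[ \delta=D\cdot f_{\ast}[\CC_0], \qquad \rho=\frac{D\cdot C_{\eta}}{\delta}. \]

Fix an integer $1\leq b\leq w$.
Lift $f$ to $\widetilde{f}:\Spec\widehat{\CO}_{\CC,\zeta}\to X$, and choose \'etale coordinates on $X$ near $\eta$.
For $h\in\CO_{X,\eta}$ define
\[ v_b(h)=\min_{\alpha}\Big(\ord_t\widetilde{f}^{\ast}(\partial^{\alpha}h)+b|\alpha|\Big). \]
This is the order of $h$ on the tube of radius $|t|^b$ around $\widetilde{f}$.
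It is a valuation, and it is independent of the choices since $b\leq w$.
If $g:\CC^{(w)}\to\p$ lifts $f$, the same formula extends $v_b$ to $\CO_{\p,g(\zeta)}$.

Let $e\geq1$ be the least value of $v_b$ on the maximal ideal $\Fm_{\eta}$. Then $e\leq b$.
If $f^{\ast}\Fm_{\eta}$ generates $(t^i)$ at $\zeta$ for some $i<w$, then also $e\leq i$.
So the ratio $b/e$ is large when the family leaves $C_{\eta}$ early and persists for long.

\begin{lemma} \label{Lemma_length}
Let $\lambda>0$.
\begin{enumerate}
\item[(i)] The ideal $\{v_b\geq\lambda\}\subset\CO_{X,\eta}$ has colength at least $\lambda^2/(4eb)$.
\item[(ii)] Let $g$ be a lift of $f$, and let $k\geq\lambda/2b$.
The $\CO_{X,\eta}$-submodule $\{v_b\geq\lambda\}\subset\CE_{k,\eta}$ has colength at least $\lambda^4/(96\,eb^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (ii). For (i) omit the variables $y_i$.
Choose \'etale coordinates $x_1,x_2,z$ near $\eta$ with $\Fm_{\eta}=(x_1,x_2)$ and $v_b(x_1)=e$.
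The completion of $\CO_{X,\eta}$ is $\kappa[[x_1,x_2]]$, where $\kappa$ is a finite extension of $\BC(z)$.
The completion of $\CE_{k,\eta}$ is the module of polynomials of degree $\leq k$ in affine fiber coordinates $y_1,y_2$ near $g(\zeta)$.
The function $v_b$ extends by continuity, and a partial derivative lowers it by at most $b$.

Let $h$ be a non-zero $\kappa$-linear combination of the monomials
\[ x_1^{i}\,x_2^{\alpha_1}y_1^{\alpha_2}y_2^{\alpha_3}, \qquad i<\lambda/2e,\quad|\alpha|\leq\lambda/2b. \]
Choose $\alpha$ occurring in $h$ with $|\alpha|$ maximal.
Then $\partial^{\alpha}h$ is a non-zero polynomial in $x_1$ of degree $<\lambda/2e$, so $v_b(\partial^{\alpha}h)<\lambda/2$.
Hence $v_b(h)<\lambda$. The colength is therefore at least the number of these monomials.
\end{proof}

\subsection{Rational curves}
Consider a family of order $w$ with a lift $g:\CC^{(w)}\to\p$.
Suppose we are given numbers $0<\gamma\leq1\leq A$ and $a\geq0$, and a $\BQ$-divisor $\Gamma$ on $\CC$ with $0\leq\Gamma\leq a\,\CC_0$.
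Assume that $w\geq2aA/\gamma$ and that every component $F$ of $\CC_0$ satisfies
\begin{equation} \label{condR}
(g^{\ast}\xi+\Gamma)\cdot F\leq-3\gamma, \qquad
\tau D\cdot f_{\ast}F\leq\gamma, \qquad
\mu_{\max}(g^{\ast}\Omega_{\p}|_F)\leq A. \tag{R}
\end{equation}
We take $b=w$.

\begin{prop} \label{Prop_rational}
For every finite collection of such families whose images in $X$ pairwise have no common component,
\[ \sum\ \rho\,\frac{\gamma^5}{A^4}\,\frac{w}{e}\ \leq\ c_4. \]
\end{prop}
\begin{proof}
Consider one of the families and set $n=\gamma k/A$.
Let $\CJ\subset\CO_{\CC\times\p}$ be the ideal of the graph of $g$, a subscheme isomorphic to $\CC^{(w)}$.
Locally $\CJ$ is generated by a regular sequence starting with $t^w$, and $\CJ/\CJ^2$ is an extension of $g^{\ast}\Omega_{\p}$ by the trivial line bundle.
Hence
\[ \CM=\big(\CO_{\CC}(k\Gamma)\boxtimes\CL_k\big)\otimes\CO_{\CC\times\p}/\CJ^n \]
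has a filtration whose graded pieces are of the form
\[ \big(\CO_{\CC}(k\Gamma)\otimes g^{\ast}\CL_k\otimes\Sym^ig^{\ast}\Omega_{\p}\big)\big|_{\CC_0}, \qquad i<n. \]
By \eqref{condR} these have $\mu_{\max}\leq-\gamma k$ on every component of $\CC_0$. Therefore
\begin{equation} \label{noH0}
H^0(\CM\otimes H^j)=0 \quad\text{for all } j\geq0 \text{ with } j\,H\cdot f_{\ast}[\CC_0]<\gamma k.
\end{equation}

The canonical section of $\CO_{\CC}(k\Gamma)$ gives a map from $\CL_k$ to the direct image of $\CM$ on $\p$.
Write its kernel as $\Fa\otimes\CL_k$. By \eqref{noH0} with $j=0$, the ideal $\Fa$ contains the base ideal of $\CL_k$.
The sheaf $G=\CE_k/\pi_{\ast}(\Fa\otimes\CL_k)$ is a subsheaf of the direct image of $\CM$ on $X$.
So it is supported on $f(\CC_0)$, and $\chi(G\otimes H^j)\leq0$ for the largest $j$ allowed in \eqref{noH0}. This gives
\[ h^1(G)\ \geq\ -\chi(G)\ \geq\ j\,(H\cdot C_{\eta})\length G_{\eta}\ \geq\ \tfrac12\rho\gamma k\,\length G_{\eta}. \]
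If $h\in\Fa$, then $t^{ak}h\in\CJ^n$, so $v_w(h)\geq wn-ak\geq wn/2$.
Lemma~\ref{Lemma_length}(ii) with $\lambda=wn/2$ shows $\length G_{\eta}\geq wn^4/(1536\,e)$. Hence
\[ h^1(G)\ \geq\ \frac{1}{3072}\,\rho\,\frac{\gamma^5}{A^4}\,\frac{w}{e}\,k^5. \]

Now apply Proposition~\ref{Prop_H1} to the intersection of the ideals $\Fa$ of all the families.
The resulting quotient of $\CE_k$ maps to the direct sum of the sheaves $G$ with cokernel of finite length.
So $\sum h^1(G)\leq c_2k^5$.
\end{proof}

\subsection{Elliptic curves}
Consider a family of order $w$ with $\delta\leq\delta_0$.
Suppose we are given an integer $a\geq0$ with $w\geq2a+2$, a rank $3$ bundle $\CW$ on $\CC^{(w)}$, and maps
\[ \varphi:\CW\to f^{\ast}\Omega, \qquad \psi:f^{\ast}\Omega\to\CW, \qquad \psi\varphi=t^a. \]
Assume that every component $F$ of $\CC_0$ satisfies:
\begin{enumerate}
\item[(E1)] $\CW|_F$ is semistable of degree $0$,
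\item[(E2)] the composition $\CW\to f^{\ast}\Omega\to\Omega_{\CC^{(w)}/R}$ is non-zero modulo $t^{a+1}$ at the generic point of $F$.
\end{enumerate}
We take $b=w-1$, so that $2a<b<w$.

\begin{lemma} \label{Lemma_tube}
Let $n=\lfloor\frac{m}{12}\sqrt{\epsilon/\delta}\rfloor$. Every Wronskian $W$ satisfies $v_b(W)\geq rbn/4$.
\end{lemma}
\begin{proof}
Let $L=\CO_X(kD)$. We will see that few sections of $L$ are visible on a tube around the family,
so that the jet map has a large cokernel there.

\emph{The tube.}
Cover the $t$-adic completion of $\CC$ by affine open sets $\Spf O$
on which $\CW$ is trivial and which $f$ maps into charts with \'etale coordinates $x=(x_1,x_2,x_3)$ and a trivialization of $L$.
Lift $f$ to $\widetilde{f}:\Spf O\to X$.
Write the image under $\varphi$ of a basis of $\CW$ as $M\,dx$, and lift the matrix $M$ to $O$.
Since $\psi\varphi=t^a$ and $w>a$, the matrix $M$ is invertible over $O[1/t]$ and $t^aM^{-1}$ has entries in $O$.
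The formula
\[ x=\widetilde{f}^{\ast}x+t^bM^{-1}y \]
defines a morphism $\Phi:\Spf O\langle y_1,y_2,y_3\rangle\to X$, where $O\langle y\rangle$ is the $t$-adic completion of $O[y]$.
For a section $s$ of $L$, the coefficient of $y^{\alpha}$ in $\Phi^{\ast}s$ is divisible by $t^{(b-a)|\alpha|}$.

Under a change of choices, $y$ transforms by the transition matrix of $\CW$, up to errors of two kinds.
The lifts cause errors divisible by $t^{w-b}$, and the non-linear terms of the coordinate change cause errors divisible by $t^{b-2a}$.
Both vanish modulo $t$.
Let $V_{\lambda}\subset V_0=H^0(X,L)\otimes R$ consist of those $s$ for which $\Phi^{\ast}s$ is divisible by $t^{\lambda}$ on all charts.
Reducing $t^{-\lambda}\Phi^{\ast}s$ modulo $t$ gives an injection
\begin{equation} \label{leading}
V_{\lambda}/V_{\lambda+1}\ \hookrightarrow\ \bigoplus_{j\leq2\lambda/b}H^0\big(\CC_0,\Sym^j\CW\otimes f^{\ast}L\big).
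\end{equation}

\emph{Counting sections.}
Let $z$ be a coordinate on $\CC$ over $R$ near the generic point of a component $F$, and let $\vartheta=M\,\partial_z\widetilde{f}^{\ast}x$.
By (E2) we have $\vartheta=t^{\sigma}\vartheta_0$ with $\sigma\leq a$ and $\vartheta_0\neq0$ modulo $t$.
The derivation
\[ \partial_z+\big((\partial_zM)M^{-1}y\big)\cdot\partial_y-t^{-b}\,\vartheta\cdot\partial_y \]
kills $\Phi^{\ast}x$, hence every $\Phi^{\ast}s$.
Since $b>2a$, its product with $t^{b-\sigma}$ is congruent to $-\vartheta_0\cdot\partial_y$ modulo $t$.
So on $F$ the image of \eqref{leading} lies in the symmetric powers of the rank $2$ subbundle $\ker\vartheta_0\subset\CW|_F$.
Using (E1) as in \eqref{h0curve} and summing over the components, the summand of degree $j$ contributes at most $2(j+1)k\delta$ dimensions once $k$ is large.
Summing over $j\leq2n$ and $\lambda<bn$ we obtain
\begin{equation} \label{fewsections}
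\length(V_0/V_{bn})\ \leq\ 5bn^3k\delta\ \leq\ \frac{5}{144}\,bn\,m^3\ \leq\ \frac{rbn}{4}.
\end{equation}

\emph{The Wronskian.}
Let $p\in X(R)$ be the image under $\Phi$ of an $R$-point of a chart.
For $s\in V_{bn}$, the derivatives of $s$ of order $\leq m$ at $p$ are divisible by $t^{b(n-m)}$.
So modulo $t^{b(n-m)}$ the jet map $V_0\to p^{\ast}J^m(L)\cong R^r$ factors through $V_0/V_{bn}$.
Since $\delta\leq\epsilon/1000$, we have $n\geq2m$.
By \eqref{fewsections} the cokernel of the jet map has length at least
\[ rb(n-m)-rbn/4\geq rbn/4. \]
Hence all maximal minors of the jet map, and therefore $W(p)$, have order at least $rbn/4$.
This holds for all $p$, so $\Phi^{\ast}W$ has order at least $rbn/4$ over $\zeta$.
Substituting $y=Mu$ gives the same bound on the tube $x=\widetilde{f}^{\ast}x+t^bu$, which is the claim.
\end{proof}

\begin{prop} \label{Prop_elliptic}
For every finite collection of such families with pairwise distinct points $\eta$,
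\[ \sum\ \rho\,\frac{w-1}{e}\ \leq\ c_5. \]
\end{prop}
\begin{proof}
Since $\dim B\leq1$, two general Wronskians $W_1,W_2$ have no common component. Hence
\[ \sum\,(D\cdot C_{\eta})\length\big(\CO_{X,\eta}/(W_1,W_2)\big)\ \leq\ (rk)^2D^3\ \leq\ 8(rk)^2. \]
By Lemmas~\ref{Lemma_tube} and~\ref{Lemma_length}(i) each length is at least $r^2n^2b/(64e)$.
Since $n^2\geq\epsilon^3k^2/(200\,\delta)$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_curves}}
Let $\ell\geq\ell_0$. To a small curve $C$ we attach the constant family $\CC=\widetilde{C}\times\Spec R$, which has $\rho=1$.

In case (ii) of Lemma~\ref{Lemma_types}, condition \eqref{condR} holds with $\Gamma=0$, $a=0$, $\gamma=1/2$ and $A=9$.
Take $w=1$, so $e=1$. Proposition~\ref{Prop_rational} bounds the number of these curves by an absolute constant.

In case (i), conditions (E1) and (E2) hold with $\CW=f^{\ast}\Omega$ and $a=0$.
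Take $w=2$, so $e=1$. By Proposition~\ref{Prop_elliptic} there are at most $c_5$ such curves.

Hence there are at most $N$ small curves for an absolute constant $N$, and they have arithmetic genus at most $1$.
Choose $c\leq\delta_0/2$ with $c\,\ell_0<1$.
For $\ell\geq\ell_0$ the curves in the statement of the theorem are small, and for $\ell<\ell_0$ there are none. \qed

\section{Boundedness of the moduli spaces} \label{Sec_bounded}
\subsection{Overview}
Fix $n$ and $d$. Let $Z\subset X$ be the reduced union of all integral curves with $H\cdot C\leq d$.
If $\ell$ is large in terms of $d$, these curves are small, so there are at most $N$ of them.
Let $I$ be the ideal of $Z$, and let $Z_j$ be the subscheme defined by $I^j$.
By Lemma~\ref{Lemma_chi}, if $\ell$ is large in terms of $d$ and $j$, then
\begin{equation} \label{star}
\chi(\CO_Y)\geq0\quad\text{for every closed subscheme } Y\subset Z_j.
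\end{equation}

Let $P(Z_j)\subset P_n(X,d)$ be the closed subscheme over which the universal sheaf $\mathbb{F}$ is annihilated by $I^j$.
It is the moduli space of stable pairs on the polarized scheme $(Z_j,H)$.
Given a projective embedding of $Z_j$, it is a closed subscheme of Le Potier's moduli space of pairs on projective space \cite{LP, PT}.
Its construction therefore works in families and commutes with base change.

A pure sheaf of degree $d$ is annihilated by $I^d$.
So the ideal $\Fa_j$ of $P(Z_j)$ is nilpotent for $j\geq d$.
From $I^j\mathbb{F}\subset\Fa_j\mathbb{F}$ we get
\begin{equation} \label{powers} \Fa_{sj}\subset\Fa_j^s. \end{equation}
The main step is to show that these ideals vanish uniformly in $X$.

\begin{prop} \label{Prop_stable}
There exist $j$ and $\ell_1$, depending only on $n$ and $d$, such that $P_n(X,d)=P(Z_j)$ whenever $\ell\geq\ell_1$.
\end{prop}

\subsection{Infinitesimal neighborhoods}
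\begin{lemma} \label{Lemma_nbhd}
For fixed $j$, the polarized schemes $(Z_j,H)$ with $\ell$ large in terms of $d$ form a bounded family.
\end{lemma}
\begin{proof}
The curve $Z$ has at most $N$ components, each of degree at most $d$ and geometric genus at most $1$.
By \eqref{star} its total delta invariant is at most $N$. So $(Z,H)$ is bounded.
By Lemma~\ref{Lemma_types} and its proof, the pullback of $\Omega$ to the normalization of $Z$ lies in a bounded family.
The sheaf $\Omega|_Z$ has colength at most $3N$ in the direct image of this pullback, so it is bounded too.

The kernel of $I/I^2\to\Omega|_Z$ is the first homology sheaf of the cotangent complex of $Z$.
It depends only on $Z$ and has finite length, so its length is bounded.
The image is the kernel of $\Omega|_Z\to\Omega_Z$. Hence $I/I^2$ is bounded.
So is $I^i/I^{i+1}$ for each $i$, being a quotient of $\Sym^i(I/I^2)$ by a subsheaf of finite length.

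We can therefore fix $s$ such that $H^s$ is very ample on $Z$, and the sheaves $(I^i/I^{i+1})\otimes H^s$ for $i<j$ are globally generated and have no $H^1$.
Then all sections of $\CO_Z\otimes H^s$ and, for $j\geq2$, of $(I/I^2)\otimes H^s$ lift to $Z_j$.
So $H^s$ embeds $Z_j$ in a projective space of bounded dimension, with one of finitely many Hilbert polynomials.
\end{proof}

\subsection{A formal limit}
Suppose Proposition~\ref{Prop_stable} is false.
Then there are threefolds $X_i$ with $\ell(X_i)\geq i$ such that the ideal $\Fa_i$ on $P_n(X_i,d)$ is non-zero.
By \eqref{powers} and nilpotency, on $X_i$ we have
\begin{equation} \label{strict} P(Z_j)\neq P(Z_{2j})\qquad\text{for } d\leq j\leq i. \end{equation}

Choose a non-principal ultrafilter on the set of indices $i$, and let $K$ be the corresponding ultrapower of $\BC$.
It is an algebraically closed field of characteristic $0$.
For a scheme $T$ of finite type over $\BC$, the set $T(K)$ is the ultrapower of $T(\BC)$.
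Hence a bounded sequence of projective schemes, coherent sheaves or morphisms has a limit over $K$.
Conversely, any finite collection of such objects over $K$ is a limit.
A constructible property holds for the limit if and only if it holds for almost all $i$, that is, on a set in the ultrafilter.

By Lemma~\ref{Lemma_nbhd} the schemes $(Z_j,H)$ of the $X_i$ have limits over $K$, which we denote by the same letters.
They form a noetherian formal scheme $\FX$ over $K$ with ideal of definition $I$.
Its complete local rings at closed points are power series rings in three variables, and
$\Omega_{\FX}=\varprojlim\Omega_{Z_{j+1}}|_{Z_j}$
is locally free of rank $3$ with trivial determinant.
Both \eqref{star} and \eqref{strict} hold on $\FX$ for all $j\geq d$.

Let $S=K[[t]]$ and $\FX_S=\FX\times\Spf S$.
We consider closed formal subschemes of $\FX_S$ on which a power of $I$ lies in $(t)$.
They are proper over $\Spf S$ and polarized by $H$.
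By Grothendieck's existence theorem we may regard them as projective $S$-schemes, and we call them \emph{$S$-curves}.
By \eqref{star} and flatness of schematic closures,
\begin{equation} \label{star2}
\chi(\CO_Y)\geq0\quad\text{for every closed subscheme $Y$ of the generic fiber of an $S$-curve.}
\end{equation}

\begin{lemma} \label{Lemma_arc}
There is a flat $S$-curve $\CY$ whose generic fiber $C$ is a geometrically integral curve of degree at most $d$, and on which $I\CO_{\CY}\neq0$.
\end{lemma}
\begin{proof}
Let $\Fa$ be the ideal of $P(Z_d)$ in $P(Z_j)$. It is nilpotent.
By \eqref{powers} the subscheme defined by $\Fa^s$ is independent of $j\geq sd$.
So the union of the $P(Z_j)$ is a noetherian formal scheme with ideal of definition $\Fa$.
By \eqref{strict}, $\Fa$ is not nilpotent in one of its complete local rings.
Hence there is a morphism from $\Spf S$ to this formal scheme with $\Fa S\neq0$.

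We obtain an $S$-flat coherent sheaf $F$ on $\FX_S$ with $I^dF\subset tF$ and $I^dF\neq0$.
Its support is an $S$-curve, and its generic fiber is pure of degree $d$.
If $I$ were nilpotent on the generic fiber, then $I^d$ would annihilate it, and so would annihilate $F$ by flatness.
Hence $I$ does not vanish on some reduced irreducible component of the support of the generic fiber.
After a finite extension of $S$ we can choose this component geometrically integral. Let $\CY$ be its closure.
\end{proof}

By \eqref{star2} the curve $C$ has arithmetic genus at most $1$.
So it has geometric genus $0$, or it is smooth of genus $1$.

\begin{lemma} \label{Lemma_unipotent}
If $C$ is smooth of genus $1$, then $\Omega_{\FX}|_C$ is an iterated extension of trivial line bundles.
\end{lemma}
\begin{proof}
Let $\CI$ be the ideal of $\CY$ in the regular formal scheme $\FX_S$.
The sheaf $\CN=(\CI/\CI^2)|_C$ is locally free of rank $2$, and there is an exact sequence
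\[ 0\to\CN\to\Omega_{\FX}|_C\to\omega_C\to0. \]
So $\det\CN$ is trivial. The ideal $\CI^2$ defines an $S$-curve.
A quotient line bundle $M$ of $\CN$ defines a subscheme $Y$ of its generic fiber with $\chi(\CO_Y)=\deg M$.
By \eqref{star2}, $\CN$ is semistable.

The derivation $\partial_t$ induces a linear map $\CN\to\CO_C$.
If this map is zero, then $\partial_t\CI\subset\CI$ by flatness.
Then for every $h\in\CI$ we have
\[ h|_{t=0}=\sum_s\frac{(-t)^s}{s!}\,\partial_t^sh\in\CI. \]
Since $\CI+(t)$ contains a power of $I$, so does $\CI$.
As $\CY$ is reduced, this contradicts $I\CO_{\CY}\neq0$.
So the map is non-zero. By semistability it is surjective, and its kernel is trivial.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_stable}}
We continue with the notation above and derive a contradiction.
Let $\widetilde{C}$ be the normalization of $C$.
The image of the pullback of $\Omega_{\FX}$ in $\omega_{\widetilde{C}}$ defines a lift of $\widetilde{C}$ to the projective bundle of $\Omega_{\FX}|_{\CY}$.
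By semistable reduction, after a finite extension of $S$ there is a regular projective model $\CC$ of $\widetilde{C}$,
with reduced nodal special fiber $\CC_0$ having smooth components, to which this lift extends.
Let $g$ be the extension, and let $f$ be the induced map from the completion of $\CC$ to $\FX$.

Choose the generic point $\zeta$ of a component of $\CC_0$ which is not contracted by $f$.
Since $I\CO_{\CY}\neq0$, we have $I\CO_{\CC,\zeta}=(t^{e_0})$ for some finite $e_0$.

Let $w>e_0$. Modulo $t^w$ the map $f$ factors through some $Z_j$, so all the data are of finite type over $K$.
For almost all $i$ they descend to a nodal curve over $\BC[t]/t^w$ with a map to $X_i$ and a lift to $\p$.
Nodal curves are unobstructed, so this curve extends over $\BC[[t]]$.
The extension is regular since $w\geq2$, and its special fiber has the same dual graph as $\CC_0$.
We have thus obtained a family of order $w$ on $X_i$ in the sense of Section~\ref{Sec_families}, with
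\begin{equation} \label{uniform} e\leq e_0, \qquad \rho\geq1/d, \qquad \delta\leq d/\ell(X_i). \end{equation}

\emph{Genus $0$.} The line bundle $g^{\ast}\xi$ has total degree at most $-2$ on $\CC_0$.
The kernel of the intersection matrix of the components of $\CC_0$ is spanned by $\CC_0$.
So there is an effective $\BQ$-divisor $\Gamma$ supported on $\CC_0$ such that $g^{\ast}\xi+\Gamma$ has negative degree on every component.
Choose $a$ with $\Gamma\leq a\,\CC_0$, and choose $\gamma$ so that the first inequality of \eqref{condR} holds.
Choose $A$ to bound $\mu_{\max}$, on all components of $\CC_0$, of the pullbacks of $\Omega_{\FX}$ and of the relative cotangent bundle of its projective bundle.
Then the third inequality holds.
These numbers do not depend on $w$.
The second inequality of \eqref{condR} holds for large $i$ by \eqref{uniform}.
Proposition~\ref{Prop_rational} gives
$\gamma^5w\leq c_4A^4de_0$
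for all large $w$, a contradiction.

\emph{Genus $1$.} By Lemma~\ref{Lemma_unipotent}, and after multiplying extension classes by powers of $t$,
the bundle $\Omega_{\FX}|_C$ extends to a bundle $\CW$ on $\CC$ which is an iterated extension of trivial line bundles.
So (E1) holds.
Scaling the identification on the generic fiber gives maps $\varphi:\CW\to f^{\ast}\Omega_{\FX}$ and $\psi:f^{\ast}\Omega_{\FX}\to\CW$ with $\psi\varphi=t^a$.
The composition in (E2) is non-zero on $C$.
Multiplying $\psi$ by a power of $t$, we may increase $a$ until (E2) holds.
Again $a$ does not depend on $w$, and $\CW,\varphi,\psi$ descend modulo $t^w$.
Proposition~\ref{Prop_elliptic} gives
$w-1\leq c_5de_0$
for all large $w$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{Thm_moduli}}
For $\ell$ large in terms of $n$ and $d$, Proposition~\ref{Prop_stable} and Lemma~\ref{Lemma_nbhd} show that
$P_n(X,d)$ is the moduli space of stable pairs on a member of a bounded family of polarized schemes.
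For the remaining threefolds $H^3$ is bounded and $K_X=0$.
By Matsusaka's big theorem in the form of \cite{KM}, the pairs $(X,H)$ then form a bounded family.
In both cases $P_n(X,d)$ is a fiber of a relative moduli space which is projective over a base of finite type. \qed

\section{Applications}
\subsection{Proof of Theorem~\ref{Thm_series}}
By Theorem~\ref{Thm_moduli}, equation \eqref{behrend} and Lemma~\ref{Lemma_Behrend} in the appendix,
each coefficient of $\PT^X_d(q)$ takes only finitely many values.
It remains to control all coefficients at once.
For bounded $\ell$ this follows from \cite{KM} and deformation invariance.
So let $\ell$ be large in terms of $d$.
If $(F,s)$ is a stable pair of degree at most $d$ with scheme-theoretic support $Y$, then $\chi(F)\geq\chi(\CO_Y)\geq0$ by \eqref{star}.
Hence $\PT^X_{d'}(q)$ contains no negative powers of $q$ for $d'\leq d$.

We use Toda's product formula \cite{T, Br}. Summed over the classes of each degree it reads
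\[
1+\sum_{d'\geq1}\PT^X_{d'}(q)v^{d'}
=\exp\Big(\sum_{d',n\geq1}(-1)^{n-1}n\,\mathsf{N}_{n,d'}\,q^nv^{d'}\Big)\cdot\Big(1+\sum_{d'\geq1}L_{d'}(q)v^{d'}\Big),
\]
where $\mathsf{N}_{n+d',d'}=\mathsf{N}_{n,d'}$, and each $L_{d'}$ is a Laurent polynomial invariant under $q\mapsto q^{-1}$.
Dividing by the exponential shows that $L_{d'}$ has no negative powers of $q$ for $d'\leq d$. So it is constant.
By induction on $d'$ and periodicity, the numbers $L_{d'}$ and $\mathsf{N}_{n,d'}$ for $d'\leq d$ are determined by the coefficients of $q^0,\dots,q^d$ in $\PT^X_1,\dots,\PT^X_d$.
Hence so is $\PT^X_d(q)$. \qed

\subsection{Proof of the corollaries}
Pardon \cite{Pa} proved the Gromov--Witten/stable pairs correspondence for all projective Calabi--Yau threefolds.
It expresses the numbers $\mathsf{GW}^X_{g,d}$ for all $g$ in terms of the rational functions $\PT^X_1,\dots,\PT^X_d$, under the change of variables $-q=e^{iu}$.
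The Gopakumar--Vafa invariants of degree $d$ are by definition determined by the Gromov--Witten invariants of degree at most $d$.
So Corollary~\ref{Cor_GW} follows from Theorem~\ref{Thm_series}.

If $X$ satisfies (i) or (ii) of Corollary~\ref{Cor_Yau}, then Theorem~\ref{Thm_curves} gives $H^3<(d/c)^3$.
Such threefolds form a bounded family by \cite{KM}. \qed

\appendix
\section{Behrend functions in families}
We record the constructibility statement used above.

\begin{lemma} \label{Lemma_Behrend}
Let $\CP\to T$ be a projective morphism of schemes of finite type over $\BC$.
Then the weighted Euler characteristic $e(\CP_t,\nu_{\CP_t})$ takes finitely many values for $t\in T(\BC)$.
\end{lemma}
\begin{proof}
Let $P\subset\p^s$ be a closed subscheme.
Let $\mathsf{C}_i$ be the irreducible components of its normal cone, with multiplicities $m_i$ and images $V_i\subset P$.
By \cite[Section 1]{B},
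\[ e(P,\nu_P)=\sum_i(-1)^{\dim V_i}\,m_i\,\deg c^M_0(V_i), \]
where $\deg c_0^M(V_i)$ is the degree of the top Chern class of the tautological bundle on the Nash blow-up of $V_i$.

By noetherian induction we may assume that $T$ is integral, and we may replace $T$ by a finite cover of a dense open subset.
So let $\CP\subset\p^s\times T$ be flat over $T$.
By generic flatness we may assume that its normal cone is flat over $T$, and hence commutes with passing to fibers.
We may also assume that the reduced components of the cone and their images in $\CP$ are flat over $T$ with integral fibers,
and that the same holds for the relative Nash blow-ups of these images.
Then every term of the formula is constant on $T$.
\end{proof}

\end{document}
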